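# Configuration spaces recognize infinite $\mathbb P^1$-loop spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, we prove that infinite $\mathbb P^1$-loop spaces are exactly the strictly grouplike algebras over the monad built from the configuration spaces $\mathrm{Conf}_n(\mathbb A^\infty)$. Equivalently, transfers along finite étale maps suffice for the motivic recognition principle. We deduce motivic Barratt–Priddy–Quillen, May approximation and Snaith splitting theorems. We also construct the spectrum of units of any normed motivic spectrum and deloop the motivic $J$-homomorphism. Over infinite perfect fields of odd characteristic $p$, the recognition principle holds after inverting $p$ and fails integrally.

## 1. Introduction

The little disks operads have long been expected to be motivic. Building on [Vai, DPP], Lindström [Lin] constructed logarithmic models of the little $2d$-disks operad from compactifications of $\mathrm{Conf}_n(\mathbb A^d)$; see also [BHK]. These results show that the operads come from algebraic geometry.

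Little disks, however, were introduced to recognize loop spaces [May]. One therefore wants to know whether algebraic configuration spaces recognize $\mathbb P^1$-loop spaces. Voevodsky raised the problem of an operadic description of such loop spaces in [Voe, §8]. We solve the case $d=\infty$ in characteristic zero. We do not treat finite $d$.

### Previous results

Garkusha and Panin [GP] computed $\Omega^\infty\Sigma^\infty$ using Voevodsky's framed correspondences. Elmanto, Hoyois, Khan, Sosnilo and Yakerson [EHKSY] then proved a recognition principle. It requires transfers along all finite syntomic maps equipped with a $K$-theoretic trivialization of the cotangent complex. The resulting models of the sphere are Hilbert schemes of framed, generally nonreduced, subschemes [EHKSY, BEHKSY]. The introduction of [EHKSY] notes that an operadic approach remained elusive.

Bachmann [Bac2] showed that motivic spaces with finite étale transfers give $\mathrm{SH}(k)$ *after inverting* $\mathbb P^1$. This does not say which spaces deloop. Bachmann and Hopkins [BHop] used such transfers to model Eilenberg–Mac Lane spaces at the characteristic. For rational étale motives, comparisons without inverting $\mathbb P^1$ are due to Ayoub [Ayo] and Vezzani [Vez].

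### New results

Let $\mathrm{Corr}^{\text{fét}}$ be the $(2,1)$-category of smooth $k$-schemes and spans $S\leftarrow S'\to X$ with $S'\to S$ finite étale. A presheaf on it is said to have *transfers*. Let $\mathbf H^{\text{fét}}$ and $\mathcal C$ be the $\infty$-categories of $\mathbb A^1$-invariant Nisnevich sheaves with transfers, with values in spaces and in ordinary spectra respectively.

The category $\mathbf H^{\text{fét}}$ is monadic over pointed motivic spaces. Its monad $\mathbb E$ preserves sifted colimits, and for smooth quasi-projective $X$ it is given by May's formula (Lemma 3.2):
$$
\mathbb E(X_+)\simeq L_{\rm mot}\coprod_{n\ge0}\operatorname*{colim}_d\ \big(\mathrm{Conf}_n(\mathbb A^d)\times X^n\big)/\Sigma_n .
$$
The quotients are taken in schemes. Thus $\mathbf H^{\text{fét}}$ is the category of algebras over the algebraic little $\infty$-disks. Call an algebra *strictly grouplike* if its sheaf $\pi_0$ is a strictly $\mathbb A^1$-invariant sheaf of groups. Connected algebras are strictly grouplike.

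Write $\Sigma^\infty\dashv\Omega^\infty$ for $\mathbb P^1$-stabilization. There is a canonical functor $L:\mathcal C\to\mathrm{SH}(k)$ extending $\Sigma^\infty$.

**Theorem A.** *Let $k$ have characteristic zero. Then $L$ is fully faithful. It induces equivalences*
$$
\mathcal C\simeq \mathrm{SH}^{\rm eff}(k),\qquad \{\text{strictly grouplike }\mathbb E\text{-algebras}\}\simeq\mathrm{SH}^{\rm veff}(k)
$$
*with effective and very effective motivic spectra.*

*If $k$ is infinite and perfect of odd characteristic $p$, then $L$ is fully faithful on $\mathcal C[1/p]$ but not on $\mathcal C$.*

**Corollary B.** *Let $k$ have characteristic zero, let $Y$ be a connected pointed motivic space, and let $X$ be smooth.*

1. *(Approximation.) $\mathbb EY\simeq\Omega^\infty\Sigma^\infty Y$.*
2. *(Barratt–Priddy–Quillen.) $\Omega^\infty\Sigma^\infty X_+\simeq\Omega L_{\rm mot}B\,\mathbb E(X_+)$. In particular,*
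$$\Omega^\infty\mathbf 1\simeq\Omega L_{\rm mot}B\Big(\coprod_{n\ge 0}B_{\text{ét}}\Sigma_n\Big).$$
3. *(Snaith splitting.) $\Sigma^\infty\Omega^\infty\Sigma^\infty Y\simeq\bigvee_{n\ge1}\Sigma^\infty D_nY$, where $D_n$ is the motivic extended power of [Bac2].*
4. *(Cancellation.) Tensoring with $(\mathbb P^1,\infty)$ is fully faithful on $\mathcal C$.*

The multiplicative norms of Bachmann and Hoyois [BH] are transfers along finite étale maps. So Theorem A also applies to multiplicative structures.

**Theorem C.** *Let $k$ have characteristic zero. For every normed motivic spectrum $E$ over $\mathrm{Sm}_k$ there is a functorial very effective spectrum $\mathrm{gl}_1E$ with $\Omega^\infty\mathrm{gl}_1E\simeq\mathrm{GL}_1E$. The classifying space $B\mathrm{GL}_1(\mathbf 1)$ of stable spherical fibrations is an infinite $\mathbb P^1$-loop space, and $J:B\mathrm{GL}_\infty\to B\mathrm{GL}_1(\mathbf 1)$ is an infinite $\mathbb P^1$-loop map.*

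The existence of $\mathrm{gl}_1$ is the problem motivating [Bac1]. The question about spherical fibrations is raised in [AERY].

### Method

We enlarge framed correspondences so that they have finite étale transfers, and we filter them by the multiplicities of their zeros. Each step of the filtration attaches a free object (§4). After applying $L$, these free objects assemble into a contractible space of jets (§5). It follows that $L$ inverts the unit of its adjunction. A calculation of $\pi_0$ shows that $L$ detects equivalences of connective objects (§6), so the unit is an equivalence.

Sections 4 and 5 are inspired by the work of Kazarian and Szűcs on classifying spaces of singular maps [Szű]. Section 6 uses Serre's splitting principle for étale algebras [GMS, §24].

## 2. Conventions and inputs

Throughout, $k$ is an infinite perfect field of exponential characteristic $p\ne2$. Thus $p=1$ in characteristic zero. Smooth schemes are separated and of finite type.

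Sheaves are Nisnevich sheaves, and we sheafify presheaves and quotients without comment. A scheme is called *henselian* if it is the henselization of a smooth scheme at a point. We write $s$ for the closed point of a henselian scheme $S$. Values on henselian schemes are called *stalks*, and they detect equivalences of sheaves. Put
$$\mathbb P=(\mathbb P^1,\infty),\qquad \langle Y,W\rangle=Y_+/(Y-W)_+\quad(W\subset Y\text{ closed}),\qquad T=\langle\mathbb A^1,0\rangle .$$

### Sheaves with transfers

Let $\mathcal N$ be the category of sheaves of spaces with transfers. Its objects are sheaves of $E_\infty$-monoids. Let $F$ be the symmetric monoidal free functor from pointed sheaves to $\mathcal N$. Let $[-]:\mathcal N\to\mathcal C$ be the symmetric monoidal left adjoint given by passing to the associated connective spectrum and localizing.

We use the standard formalism of [Bac2, §3] and [EHKSY, §3.2]. Forgetting transfers commutes with sheafification, motivic localization and sifted colimits. As a functor to sheaves of $E_\infty$-monoids, or of spectra, it preserves all colimits. These facts rest on the observation that a finite étale cover of a henselian scheme is a sum of henselian schemes.

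The sections of $F(X_+)$ are spans. Consequently, for a pointed sheaf of sets $Y$ and henselian $S$,
$$
F(Y)(S)=\mathrm{Sym}\,\{(S',y): S'\to S\text{ connected finite étale},\ y\in Y(S')\smallsetminus *\},\tag{2.1}
$$
where $\mathrm{Sym}$ denotes the free $E_\infty$-monoid on a groupoid.

### Results we use

**(I1)** There is a colimit-preserving symmetric monoidal functor $L:\mathcal C\to\mathrm{SH}(k)$ with $L[F(-)]\simeq\Sigma^\infty$ [Bac2, Theorem 1.1]. Its right adjoint $R$ preserves colimits, since $L$ sends compact generators to compact objects. The underlying $S^1$-spectrum of $RE$ is $\Omega^\infty_{\mathbb G_m}E$.

**(I2)** For smooth $X$, the canonical map $\mathrm{Fr}(X_+\wedge S^1)\to\Omega^\infty\Sigma^\infty(X_+\wedge S^1)$ is a motivic equivalence [GP, Theorem 10.7]. Here $\mathrm{Fr}$ denotes Voevodsky's stable framed correspondences, recalled in §3.

**(I3)** We use the following theorems of Morel [Mor1, Mor2].

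- Motivic localization of $S^1$-spectra preserves connectivity, and $\Sigma^\infty X_+$ is connective.
- A sheaf of spectra is $\mathbb A^1$-invariant if and only if its homotopy sheaves are strictly $\mathbb A^1$-invariant. For $i\ge1$, the sheaf $\pi_i$ of a motivic space is strictly $\mathbb A^1$-invariant whenever it is abelian.
- Strictly $\mathbb A^1$-invariant sheaves are closed under kernels and cokernels. They are *unramified*: sections over a connected smooth scheme inject into the generic stalk, and a generic section extends if it extends over all points of codimension one.
- We have $\pi_0\Omega^\infty\mathbf 1=\underline{GW}$. The map $u\mapsto\langle u\rangle$ makes it the free strictly $\mathbb A^1$-invariant sheaf on the sheaf of sets $\mathbb G_m/2$ [Mor2, Theorem 3.46].

**(I4)** Pullbacks to points are jointly conservative on $\mathrm{SH}(S)$ for smooth $S$ [BH, Proposition B.3]. For a field $K$, pullback to its perfect closure is an equivalence on $\mathrm{SH}(K)[1/p]$ [EK].

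Connectivity and homotopy sheaves in $\mathcal C$ are those of the underlying $S^1$-spectra. By (I3), $\mathcal C_{\ge0}$ is generated under colimits by the objects $[FX_+]$. By Zariski descent we may restrict to affine $X$ admitting an étale map to an affine space. In particular, tensor products and $RL$ preserve connective objects.

We also use two elementary facts.

**(2.2)** If $W$ has codimension at least $c$ in a smooth scheme $Y$, then $[F\langle Y,W\rangle]$ and $\Sigma^\infty\langle Y,W\rangle$ are $c$-connective. To see this, stratify $W$ by smooth schemes and apply homotopy purity [MV].

**(2.3)** A map of presheaves $A\to A'$ is a motivic equivalence if $A\times_{A'}S\to S$ is one for every smooth affine $S\to A'$. Indeed, $A'$ is locally the colimit of these $S$, and colimits of presheaves are universal.

## 3. Framed correspondences with finite étale transfers

Let $Y$ be smooth and $W\subset Y$ closed. A *germ* over $S$ with values in $(Y,W)$ is a pair $(U,f)$ such that

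- $U\to S$ is étale, separated and of finite type;
- $f:U\to Y$ is a morphism whose *support* $Z=f^{-1}(W)$ is finite over $S$.

A *refinement* is a morphism $U'\to U$ over $S\times Y$ that induces an isomorphism of supports. Refinements admit a calculus of right fractions. Let $G(Y,W)(S)$ be the groupoid obtained by inverting them. Parallel isomorphisms that agree on supports are equal, because their equalizer is open.

Base change and composition with finite étale maps make $G(Y,W)$ a presheaf with transfers. The germs with empty support form a contractible component, which is the zero element.

The next lemma is a version with transfers of Voevodsky's lemma [GP, §3].

**Lemma 3.1.** *The sheafification of $G(Y,W)$ is $F\langle Y,W\rangle$.*

*Proof.* The evident map $F(Y_+)\to G(Y,W)$ sends $F((Y-W)_+)$ to zero, so it factors through $F\langle Y,W\rangle$.

Over a henselian $S$, every germ has an initial refinement, namely the union of the components of $U$ that meet $Z$. These components are finite étale over $S$. Thus $G(Y,W)(S)$ is the groupoid of finite étale $S'\to S$ together with a map $S'\to Y$ sending all closed points into $W$. This agrees with (2.1). ∎

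For smooth $X$, let $V_N(X)(S)$ be the groupoid of germs
$$\xi=(U\to\mathbb A^N_S,\ \ \varphi:U\to\mathbb A^N,\ \ g:U\to X)$$
with values in $(\mathbb A^N\times X,0\times X)$ whose support $Z=\varphi^{-1}(0)$ is finite over $S$. Then $Z$ is a relative complete intersection, so it is finite locally free over $S$.

Voevodsky's $\mathrm{Fr}_N(X)\subset V_N(X)$ is the subpresheaf on which $Z\to\mathbb A^N_S$ is a closed immersion. Dropping that condition is what gives $V_N(X)$ transfers. Product with the germ $(\mathbb A^1,\mathrm{id})$ defines maps $V_N\to V_{N+1}$. Let $\mathrm{Fr}\subset V$ be the colimits over $N$. Note that $V_0(X)=F(X_+)$.

Equivalently, $V_N(X)(S)$ consists of the germs over $(\mathbb P^1)^N_S$ that restrict to zero on the divisors at infinity. Lemma 3.1 therefore gives a map
$$F(\mathbb P^{\wedge N})\otimes V_N(X)\to F(T^{\wedge N}\wedge X_+)\tag{3.1}$$
in $\mathcal N$. On $\mathrm{Fr}_N(X)$ it is induced by Voevodsky's collapse map $\mathbb P^{\wedge N}\wedge\mathrm{Fr}_N(X)\to T^{\wedge N}\wedge X_+$.

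Applying $L[-]$ and cancelling $\mathbb P\simeq T$ gives
$$\epsilon:L[V_N(X)]\to\Sigma^\infty X_+ .$$
These maps are natural in pointed maps of $X_+$. They are compatible as $N$ increases, because the germ $(\mathbb A^1,\mathrm{id})$ represents $\mathbb P\to T$. For $N=0$, $\epsilon$ is the identity.

**Lemma 3.2.** *The inclusion $\mathrm{Fr}(X)\to V(X)$ is a motivic equivalence. For quasi-projective $X$, so is the map*
$$\coprod_n\operatorname*{colim}_d\big(\mathrm{Conf}_n(\mathbb A^d)\times X^n\big)/\Sigma_n\to F(X_+).$$

*Proof.* Put $\widetilde V_N=\operatorname{colim}_dV_N(X\times\mathbb A^d)$. A section is a germ $\xi$ together with a finitely supported sequence $e=(e_1,e_2,\dots)$ of germs of functions on $U$. Define
$$\widetilde V_N\to V(X),\qquad(\xi,e)\mapsto\big(U\times\mathbb A^d,\ (\varphi,\,y-e),\ g\big),$$
where $y$ denotes the coordinates on $\mathbb A^d$. Let $\widetilde V_N^\circ$ be the preimage of $\mathrm{Fr}(X)$. It is defined by the condition that $e$ and the coordinates on $\mathbb A^N$ embed $Z$ in $\mathbb A^{N+d}_S$.

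The projection $\widetilde V_N\to V_N(X)$ is an $\mathbb A^1$-homotopy equivalence, by scaling $e$. We claim that $\widetilde V_N^\circ\to V_N(X)$ is also a motivic equivalence.

By (2.3), fix $\xi$ over an affine $S$. Then $U$ is quasi-affine, so some $e^0=(e^0_1,\dots,e^0_c)$ embeds $Z$. Let $\sigma e=(0,e_1,e_2,\dots)$. At each point of the base, the homotopy $(1-t)e+t\sigma e$ preserves the linear span of the $e_i$. It therefore preserves the embedding condition, which can be checked on fibres. Apply this homotopy $c$ times, and then use the linear homotopies
$$(0,\dots,0,e)\rightsquigarrow(e^0,e)\rightsquigarrow(e^0,0).$$
This contracts the fibre over $\xi$ and proves the claim. The case $N=0$ is the second assertion of the lemma.

It follows that $\widetilde V_N^\circ\to\widetilde V_N$ is a motivic equivalence. Setting $e=0$ gives a factorization of maps of arrows
$$(\mathrm{Fr}_N\to V_N)\longrightarrow(\widetilde V_N^\circ\to\widetilde V_N)\longrightarrow(\mathrm{Fr}\to V).$$
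Apply $L_{\rm mot}$, which commutes with filtered colimits, and evaluate on a smooth scheme. Any lifting problem of a sphere inclusion $\partial D^n\to D^n$ against the last arrow factors through the first arrow for some $N$. It then factors through an equivalence, so it has a solution. Hence the last arrow is an equivalence. ∎

**Proposition 3.3.** *The adjoint $[V(X)]\to R\Sigma^\infty X_+$ of $\epsilon$ is an equivalence. It identifies $[V_0(X)]\to[V(X)]$ with the unit $\eta:[FX_+]\to RL[FX_+]$.*

*Proof.* We have $V(X\sqcup X')=V(X)\times V(X')$. So evaluating $V$ on the simplicial object $X_+\wedge S^1$ gives the bar construction $BV(X)$. Consider
$$\mathrm{Fr}(X_+\wedge S^1)\to BV(X)\to\Omega^\infty\Sigma^\infty(X_+\wedge S^1).$$
The first map is a motivic equivalence by Lemma 3.2, and the composite is one by (I2). Hence so is the second map, which is a map in $\mathcal N$. Its target is the zeroth space of the connective object $\Sigma R\Sigma^\infty X_+$. Applying $[-]$ gives $\Sigma[V(X)]\simeq\Sigma R\Sigma^\infty X_+$.

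The last assertion holds because $\epsilon$ is the identity on $V_0$. ∎

## 4. The multiplicity filtration

Fix $N\ge1$. The *multiplicity* of a germ at $z\in Z$ is the length of the geometric fibre of $Z\to S$ at a point above $z$. Let $V^r\subset V_N(X)$ consist of the germs with all multiplicities at most $r$. These subpresheaves are stable under transfers, they exhaust $V_N(X)$, and $V^0=0$.

Let $M_r=M_r(X)\subset\mathrm{Fr}_N(X)$ consist of the germs whose support has degree $r$ over $S$. For $\xi\in M_r(S)$, call a point of $S$ *punctual* if the geometric fibre of $Z$ over it has exactly one point. The punctual points form a closed subset $S_0\subset S$. Let $M_r'\subset M_r$ be defined by the condition $S_0=\emptyset$, so that $M'_r=M_r\cap V^{r-1}$. Put
$$Q_r(X)=M_{r+}/M'_{r+}.$$

**Proposition 4.1.** *For $r\ge1$, the following square is a pushout in $\mathcal N$:*
$$\begin{array}{ccc}F(M'_{r+})&\to&F(M_{r+})\\ \downarrow&&\downarrow\\ V^{r-1}&\to&V^r.\end{array}$$
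*In particular, the cofibre of $[V^{r-1}]\to[V^r]$ is $[FQ_r(X)]$.*

*Proof.* We check this on a henselian $S$. Every germ is uniquely a sum of germs with connected support. So $V^r(S)$ is the free $E_\infty$-monoid on the groupoid of its connected germs.

Let $\xi$ be connected, and let $z$ be the closed point of the local scheme $Z$. Let $S'\to S$ be the finite étale cover corresponding to the separable closure of $k(s)$ in $k(z)$. Since $Z$ is henselian, it has a canonical map to $S'$. This map extends to a refinement of $U$, namely an open subscheme of $U\times_SS'$. Thus $\xi$ is the transfer of a germ $\xi'$ over $S'$.

The closed geometric fibre of $Z\to S'$ has one point. Hence the degree of $Z\to S'$ is the multiplicity of $\xi$ at $z$, and this is the largest multiplicity of $\xi$. Moreover, the closed fibre of $Z\to\mathbb A^N_{S'}$ is finite, unramified and radicial, so it is a closed immersion. By Nakayama's lemma, $Z\to\mathbb A^N_{S'}$ is a closed immersion. So if $\xi$ lies in $V^r$ but not in $V^{r-1}$, then $\xi'\in M_r(S')\smallsetminus M'_r(S')$.

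Conversely, let $S'\to S$ be connected and finite étale, and let $\xi'\in M_r(S')\smallsetminus M_r'(S')$. The closed point $s'$ is punctual. Hence the support is local, and $k(s')$ is the separable closure of $k(s)$ in $k(z)$. So the construction above recovers $(S',\xi')$ from its transfer.

These constructions are inverse equivalences of groupoids. By (2.1), both rows of the square are therefore obtained by freely adjoining the same groupoid of generators $(S',\xi')$. ∎

## 5. Comparison with the space of jets

**Theorem 5.1.** *For all $N\ge1$ and all smooth $X$, the map $\epsilon:L[V_N(X)]\to\Sigma^\infty X_+$ is an equivalence after inverting $p$.*

*Proof.* **Step 1: jets.** For an $N$-tuple $\psi$ of power series in $x=(x_1,\dots,x_N)$ over a field $K$, put $\mu(\psi)=\dim_K K[[x]]/(\psi)$. By Nakayama's lemma,
$$\mu(\psi)\le r\iff\dim_K K[[x]]/\big((\psi)+(x)^{r+1}\big)\le r .$$
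So $\mu\le r$ is an open condition that depends only on the $r$-jet.

Fix $m\geq 1$, and let $0\le r\le m$. Let $P=\mathbb A^N\times J$ be the affine space of $N$-tuples of polynomials of degree at most $m$, where $J$ consists of those with zero constant term. Let $P^r\subset P$ and $J^r\subset J$ be the open loci $\mu\le r$. Then $J^0=\emptyset$. For $r\ge1$, the open subset $\mathbb A^N\times J^r\subset P^r$ contains $P^r-P^{r-1}=0\times(J^r-J^{r-1})$. By excision,
$$P^r/P^{r-1}=T^{\wedge N}\wedge J^r/J^{r-1}.\tag{5.1}$$

Let $\widehat P(S)$ be the set of étale germs, along the zero section of $\mathbb A^N_S$, of maps $(\psi,h)$ to $\mathbb A^N\times X$. Let $\widehat P^r$ be the subpresheaf on which $\mu(\psi)\le r$ at all points. The map
$$\tau:\widehat P^r\to P^r\times X,\qquad(\psi,h)\mapsto(\psi_{\le m},h(0))$$
is an $\mathbb A^1$-homotopy equivalence. A homotopy inverse is the inclusion, with homotopy $\big(\psi_{\le m}+t(\psi-\psi_{\le m}),\ h(tx)\big)$.

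A germ $\xi=(U,\varphi,g)$ has an expansion map
$$\mathrm{ex}:U\to\widehat P,\qquad u\mapsto\big(x\mapsto(\varphi,g)(u+x)\big),$$
which makes sense because $U\to\mathbb A^N_S$ is étale. Write $\tau\circ\mathrm{ex}=(\varphi,j,g)$ with $j:U\to J$. The function $\mu\circ\mathrm{ex}$ is the multiplicity on $Z$ and is zero elsewhere.

**Step 2: a filtered map.** Replacing $g$ by $(j,g)$ defines a map $V_N(X)\to V_N(J\times X)$. It commutes with transfers, since for étale $S'\to S$ the expansions over $S'$ and over $S$ agree. It sends $V^r$ into the full subpresheaf $V_N(J^r\times X)$. Composing with $\epsilon$ gives compatible maps
$$\theta_r:L[V^r]\to\Sigma^\infty(J^r\times X)_+ .$$
By naturality of $\epsilon$, projecting to $\Sigma^\infty X_+$ recovers the original map $\epsilon$.

We show by induction that $\theta_r[1/p]$ is an equivalence. Both sides vanish for $r=0$. For $r\ge1$, Proposition 4.1 and the description of (3.1) on $\mathrm{Fr}_N$ identify the map on filtration quotients. Using (5.1), it is the desuspension of the collapse map
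$$\kappa:\mathbb P^{\wedge N}\wedge Q_r(X)\to P^r/P^{r-1}\wedge X_+ .$$

**Step 3: factoring $\kappa$.** For $\xi\in M_r(S)$, let $\Gamma\subset Z\subset\mathbb A^N_S$ be the preimage of $S_0$. Choose $U$ so that $Z$ is its own preimage under $U\to\mathbb A^N_S$. The restriction of $\kappa$ along $\xi$ is the composite
$$\mathbb P^{\wedge N}\wedge\langle S,S_0\rangle\xrightarrow{\alpha_\xi}\langle\mathbb A^N_S,\Gamma\rangle\cong\langle U,\Gamma\rangle\xrightarrow{(x,\mathrm{ex})}\mathbb A^N_+\wedge\widehat P^r/\widehat P^{r-1}\xrightarrow{\tau}P^r/P^{r-1}\wedge X_+ .$$
Here $\alpha_\xi$ is the collapse map, the isomorphism is Nisnevich excision, and the last map also projects away $\mathbb A^N$. These are maps of sheaves of sets. They are natural in $(S,\xi)$ and independent of the choice of $U$.

Taking the colimit over $(S,\xi)$ factors $\kappa$ as
$$\mathbb P^{\wedge N}\wedge Q_r(X)\xrightarrow{\alpha}D\xrightarrow{\beta}\mathbb A^N_+\wedge\widehat P^r/\widehat P^{r-1}\xrightarrow{\tau}P^r/P^{r-1}\wedge X_+ .$$
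By universality of colimits, $D$ is the quotient of $\mathbb A^N\times M_r$ by the subpresheaf of pairs $(z,\xi)$ for which the section $z$ misses $\Gamma$. We already know that $\tau$ is a motivic equivalence.

*The map $\beta$ is an isomorphism.* Let $S$ be henselian. A non-base point of $D(S)$ is a pair $(z,\xi)$ such that the closed fibre of $Z$ is supported at $z(s)$. Such a $\xi$ determines a map $(\varphi,g)$ on the henselization of $\mathbb A^N_S$ at $z(s)$, with $\varphi$ of multiplicity $r$ at that point.

Conversely, spread out such a pair $(\varphi,g)$ to an étale neighbourhood. Its zero scheme is quasi-finite at $z(s)$. Since $S$ is henselian, the zero scheme has a unique open and closed local piece through $z(s)$ that is finite over $S$. This piece has degree $r$ and embeds in $\mathbb A^N_S$ by Nakayama's lemma. Discarding the other zeros recovers $\xi$.

Translation by $z$ identifies these data with the pairs in $\mathbb A^N(S)\times(\widehat P^r(S)\smallsetminus\widehat P^{r-1}(S))$. This identification is $\beta$.

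*Each $\Sigma^\infty\alpha_\xi[1/p]$ is an equivalence.* Suppose first that $r$ is invertible in $k$. The barycentre
$$b=\tfrac1r\mathrm{Tr}_{Z/S}(x)\in\mathbb A^N(S)$$
satisfies $\Gamma=b(S_0)$. Translation by $b$ identifies $\alpha_\xi$ with the motivic equivalence $(\mathbb P^{\wedge N}\to T^{\wedge N})\wedge\langle S,S_0\rangle$. This settles characteristic zero.

In general, $\Sigma^\infty\alpha_\xi$ is the image of the same map formed in $\mathrm{SH}(S)$ under the left adjoint of pullback. By (I4), it suffices to check that map over the perfect closure of each residue field of $S$. Outside $S_0$ both sides vanish. Over $S_0$ it becomes the collapse of $\mathbb P^{\wedge N}$ at a rational point of $\mathbb A^N$, which is an equivalence.

Passing to the colimit, $\Sigma^\infty\alpha[1/p]$ is an equivalence. Hence so are $\Sigma^\infty\kappa[1/p]$ and $\theta_r[1/p]$.

**Step 4: convergence.** Take $m=r$. After inverting $p$, the cofibre of $\epsilon:L[V^r]\to\Sigma^\infty X_+$ is $\Sigma^\infty(J/J^r\wedge X_+)$. Suppose $r\ge c^N$, and consider the $c$-dimensional linear subspace
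$$\Lambda=\{(f(x_1),\dots,f(x_N)):f(0)=0,\ \deg f\le c\}\subset J .$$
Its nonzero geometric points satisfy $\mu=(\operatorname{ord}f)^N\le r$. So the closed cone $J-J^r$ meets $\Lambda$ only at the origin, and therefore has codimension at least $c$.

By (2.2) the cofibre is $c$-connective for all $r\ge c^N$. The colimit of these cofibres over $r$ is thus $c$-connective for every $c$, so it vanishes. ∎

## 6. The zeroth homotopy sheaf

Write $*=\operatorname{Spec}k$ and $\mathcal B=\pi_0[FS^0]$. Let $\mathcal M$ be a strictly $\mathbb A^1$-invariant sheaf. Homomorphisms $\mathcal B\to\mathcal M$ are the same as *additive invariants*. Such an invariant assigns to each isomorphism class of finite étale covers $S'\to S$ an element $c(S')\in\mathcal M(S)$, compatibly with base change and disjoint unions.

The proof of the next lemma is Serre's [GMS, §24], applied to $\mathcal M$.

**Lemma 6.1.** *An additive invariant that vanishes on étale algebras of degree at most $2$ over function fields is zero.*

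*Proof.* Since $\mathcal M$ is unramified, vanishing may be checked over function fields. We induct on the degree $n\ge3$.

Let $\Delta$ be the discriminant hypersurface in the space $\mathbb A^n$ of monic polynomials. Let $c_n\in\mathcal M(\mathbb A^n-\Delta)$ be the invariant of the universal cover. The hypersurface $\Delta$ is irreducible, and at its generic point the polynomial has one double root and $n-2$ simple roots. Over the henselization at that point, the universal polynomial therefore factors into polynomials of degrees $2$ and $n-2$.

By additivity and induction, $c_n$ vanishes over the fraction field of this henselization. By Nisnevich descent it extends over the generic point of $\Delta$, and by unramifiedness it extends to $\mathbb A^n$. So $c_n$ is constant. It vanishes at a split polynomial, hence $c_n=0$. Every étale algebra over an infinite field is monogenic, which completes the induction. ∎

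**Proposition 6.2.** *The unit induces an isomorphism $\rho:\mathcal B\to\pi_0R\mathbf 1=\underline{GW}$.*

*Proof.* For a unit $u$ on $S$, let $q(u)\in\mathcal B(S)$ be the class of $S[\sqrt u]$. We first check that
$$\rho q(u)=\langle2\rangle+\langle2u\rangle .\tag{6.1}$$
It suffices to work over $K=k(u)$ with $u$ transcendental. The map $\epsilon$ assigns to each germ in $V_1(*)(K)$ a degree in $GW(K)$. The degree is additive and $\mathbb A^1$-invariant, and a simple rational zero with derivative $a$ has degree $\langle a\rangle$.

The cover $K'=K(\sqrt u)$ stabilizes to the germ $(\mathbb A^1_{K'},x)$, which is homotopic to $(\mathbb A^1_{K'},x-\sqrt u)$. The latter has support $\{x^2=u\}\subset\mathbb A^1_K$ and derivative $1$ there. It is therefore linearly homotopic to $(\mathbb G_m,(x^2-u)/2x)$. The family $(x^2+\lambda x-u)/2x$ joins this germ to $(x-1)(x+u)/2x$. So the degree is
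$$\langle2(1+u)\rangle+\langle2u(1+u)\rangle=\langle2\rangle+\langle2u\rangle,$$
by the relation $\langle a\rangle+\langle b\rangle=\langle a+b\rangle+\langle ab(a+b)\rangle$. This proves (6.1).

By (I3) there is a homomorphism
$$\sigma:\underline{GW}\to\mathcal B,\qquad\langle u\rangle\mapsto q(2u)-q(2)+1 .$$
By (6.1), $\rho\sigma=\mathrm{id}$. Consider the additive invariant $\mathcal B\to\operatorname{coker}\sigma$. Taking $u=1$ shows that it kills $1$. Taking $u=1/2$ and using $q(1)=2$ shows that it kills $q(2)$. It then kills every $q(u)$, so it is zero by Lemma 6.1. Thus $\sigma$ is surjective and $\rho$ is an isomorphism. ∎

In the next two lemmas, $X$ is affine and has an étale map $\nu:X\to\mathbb A^d$.

**Lemma 6.3.** *If $r$ is invertible in $k$, the map $Q_r(*)\wedge X_+\to Q_r(X)$ given by constant labels is a motivic equivalence.*

*Proof.* For $\xi\in M_r(\mathbb A^d)(S)$, let $\bar g=\frac1r\mathrm{Tr}_{Z/S}(g)\in\mathbb A^d(S)$. Use this map to form
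$$A=M_r(\mathbb A^d)\times_{\mathbb A^d}X .$$
The map $M_r(*)\times X\to A$ is an $\mathbb A^1$-homotopy equivalence over $M_r(*)$, by contracting $g$ linearly to $\bar g$.

Let $\widetilde A\subset M_r(X)\times_{\mathbb A^d}X$ consist of the pairs $(\xi,y)$ such that, over each punctual geometric point of the base, $g$ sends the unique point of the fibre to the value of $y$. We have maps
$$M_r(*)\times X\to\widetilde A,\qquad A\leftarrow\widetilde A\to M_r(X).$$
It suffices to show that the last two maps become isomorphisms of sheaves after collapsing the preimages of $M_r'(*)$.

Let $S$ be henselian with $s$ punctual. The point $z=b(s)$ of the closed fibre is rational over $k(s)$, and any label in $\mathbb A^d$ takes its average value there. Given $g:U\to X$, Hensel's lemma gives a unique lift $y$ of $\overline{\nu g}$ with $y(s)=g(z)$. Given $\nu g$ and $y$, it gives a unique germ $g$ satisfying the same equation.

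The condition at the other punctual points is then automatic. Indeed, $g\circ b$ and $y$ are maps from the connected reduced scheme $S_0$ to $X$. They agree at $s$ and after composition with the separated étale map $\nu$, so they are equal. ∎

The following lemma is needed only in positive characteristic. Its proof uses the comparison of equational and normal framings from [EHKSY, §2].

**Lemma 6.4.** *For $r\ge3$, the object $[FQ_r(X)]$ is $2$-connective.*

*Proof.* Let $\mathcal H(S)$ be the set of triples consisting of a subscheme $Z\subset\mathbb A^N_S$ that is finite locally free of degree $r$, a trivialization $\mathcal O_Z^N\cong I_Z/I_Z^2$, and a map $g_0:Z\to X$.

Put $m=r(N+1)$, and let $P'$ be the space of polynomial maps $\mathbb A^N\to\mathbb A^d$ of degree at most $m$. Let $Y$ classify the following data:

- a pair $(\psi,\chi)\in P\times P'$;
- an open subscheme $Z\subset\psi^{-1}(0)$ that is finite of degree $r$ over the base;
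- a lift $g_0:Z\to X$ of $\chi|_Z$.

The choice of $Z$ is represented by an open subscheme of a relative Hilbert scheme, and the choice of $g_0$ by a Weil restriction. Both choices lift uniquely along nilpotent thickenings. So $Y$ is a scheme of finite type, étale over $P\times P'$.

Consider the forgetful maps $M_r(X)\to\mathcal H\leftarrow Y$ over an affine $S\to\mathcal H$. Their fibres consist of lifts of the trivialization to $I_Z$, together with extensions of $\nu g_0$. For $M_r(X)$ these are germs of functions, and for $Y$ they are polynomials of degree at most $m$. Such polynomials exist, because $\mathcal O_S[x]/I_Z^2$ is locally free of rank $m$ and is therefore spanned by monomials of degree at most $m$. Linear homotopies contract both fibres. By (2.3), $Q_r(X)\simeq\langle Y,Y_0\rangle$, where $Y_0$ is the punctual locus.

The set $J-J^1$ is the irreducible hypersurface on which the linear part has determinant zero. It contains $(x_1^2,x_2,\dots,x_N)\in J^2$, so $J-J^2$ has codimension at least $2$. At a point of $Y_0$, the tuple $\psi$ is a translate of an element of $J-J^2$. Since $\dim P=N+\dim J$ and $Y\to P\times P'$ is étale, $Y_0$ has codimension at least $2$. Now apply (2.2). ∎

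**Proposition 6.5.** *For connective $E\in\mathcal C$, the map $\pi_0E\to\pi_0RLE$ is an isomorphism. Consequently, if $E$ is connective and $LE=0$, then $E=0$.*

*Proof.* Both $\pi_0$ and $\pi_0RL$ preserve colimits as functors from $\mathcal C_{\ge0}$ to strictly $\mathbb A^1$-invariant sheaves. So we may take $E=[FX_+]$ with $X$ as above.

Constant labels give maps
$$[V_N(*)]\otimes[FX_+]\to[V_N(X)],$$
compatible with $N$ and with the squares of Proposition 4.1. On the $r$-th filtration quotient this map is an equivalence for $r=1,2$, by Lemma 6.3. For $r\ge3$ its cofibre is $2$-connective, by Lemma 6.3 in characteristic zero and by Lemma 6.4 in general. Hence $[V(*)]\otimes[FX_+]\to[V(X)]$ is an isomorphism on $\pi_0$.

By Propositions 3.3 and 6.2, $[FS^0]\to[V(*)]$ is an isomorphism on $\pi_0$. This remains true after tensoring with the connective object $[FX_+]$. Therefore $[FX_+]\to[V(X)]$ is an isomorphism on $\pi_0$, and Proposition 3.3 identifies this map with the unit.

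For the last assertion, apply the first to successive shifts of $E$. This shows that all homotopy sheaves of $E$ vanish. ∎

## 7. Proofs of Theorem A and Corollary B

**Full faithfulness.** Let $X$ be smooth, and let $C$ be the cofibre of $\eta:[FX_+]\to RL[FX_+]$. It is connective. By Proposition 3.3 and Theorem 5.1, the counit $\epsilon$ is an equivalence after inverting $p$. Since $\epsilon\circ L\eta=\mathrm{id}$, we get $L(C[1/p])=0$. Proposition 6.5 gives $C[1/p]=0$.

The functor $RL$ preserves colimits, so the unit is an equivalence on all of $\mathcal C[1/p]$. Thus $L$ is fully faithful there.

**The equivalences.** Let $p=1$. Comparing generators shows that $L$ identifies $\mathcal C$ with $\mathrm{SH}^{\rm eff}(k)$ and $\mathcal C_{\ge0}$ with $\mathrm{SH}^{\rm veff}(k)$.

Grouplike objects of $\mathcal N$ are the same as connective sheaves of spectra with transfers. By (I3), such a sheaf of spectra is $\mathbb A^1$-invariant exactly when its zeroth space is $\mathbb A^1$-invariant and its $\pi_0$ is strictly $\mathbb A^1$-invariant. So $\mathcal C_{\ge0}$ is the category of strictly grouplike algebras.

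**Corollary B.** If $Y$ is connected, then so are $FY$ and its motivic localization $\mathbb EY$ [MV]. Hence $\mathbb EY$ is strictly grouplike, and it is the zeroth space of $[FY]\simeq R\Sigma^\infty Y$. This proves (1).

For (2), take $Y=S^1\wedge X_+$ and loop once. Part (3) follows from (1) and the splitting $\Sigma^\infty\mathbb EY\simeq\bigvee_{n\ge1}\Sigma^\infty D_nY$ of free algebras [Bac2, §3]. Part (4) holds because $L$ is fully faithful and inverts $\mathbb P$.

**Failure in odd characteristic $p$.** A finite étale map $S'\to S$ of degree prime to $p$ induces a split epimorphism of $p$-local suspension spectra. Indeed, its composite with the transfer is invertible in $\mathrm{SH}(S)_{(p)}$ by (I4), since at each point it is a unit of $GW(K)_{(p)}=\mathbb Z_{(p)}$.

Let $\Pi\subset\Sigma_n$ be a Sylow $p$-subgroup. The space $B_{\text{ét}}\Pi$ is motivically contractible [Bac3, Proposition 2.1]. Apply the preceding observation to $\mathrm{Conf}_n(\mathbb A^d)/\Pi\to\mathrm{Conf}_n(\mathbb A^d)/\Sigma_n$ and let $d\to\infty$. The split monomorphism $\mathbf 1\to\Sigma^\infty(B_{\text{ét}}\Sigma_n)_+$ is then surjective on $p$-local homotopy sheaves, so it is a $p$-local equivalence. Hence the degree map
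$$BF(S^0)\to B\mathbb N\simeq B\mathbb Z$$
is a $p$-local stable equivalence.

Suppose $L$ were fully faithful. The proof of Corollary B(1) would give $L_{\rm mot}BF(S^0)\simeq\Omega^\infty\Sigma^\infty S^1$. For $j\ge1$, every pointed map $T^{\wedge j}\to B\mathbb Z$ is null. So every stable map $T^{\wedge j}\to S^1$ would be $p$-locally null, and the suspension spectrum of projective $p$-space would split $p$-locally into spheres. This contradicts the formula $P^1(h)=h^p\ne0$ for the hyperplane class $h$, where $P^1$ is the stable operation of [Pri]. ∎

## 8. Units and the $J$-homomorphism

Let $k$ have characteristic zero, and let $E$ be a normed spectrum. Its norms make $\Omega^\infty E$ a presheaf with transfers whose underlying monoid structure is multiplication [BH, §7]. The subspace of units $\mathrm{GL}_1E$ is therefore an object of $\mathbf H^{\text{fét}}$. We must show that it is strictly grouplike.

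Put $\mathcal R=\pi_0\Omega^\infty E$. This is a strictly $\mathbb A^1$-invariant sheaf of rings, and $\pi_0\mathrm{GL}_1E=\mathcal R^\times$.

**Lemma 8.1.** *For every finitely generated field $K/k$, we have $H^1_{\rm Nis}(\mathbb A^1_K,\mathcal R^\times)=0$.*

*Proof.* For a closed point $x$, let $O_x$ be the henselian local ring and $K_x$ its fraction field. A torsor is trivial generically and over each $O_x$. So the group in question is the cokernel of
$$\mathcal R^\times(K(t))\to\bigoplus_x\mathcal R^\times(K_x)/\mathcal R^\times(O_x).$$
Given $u\in\mathcal R^\times(K_x)$, it suffices to find $v\in\mathcal R^\times(\mathbb A^1_K-x)$ with $u/v\in\mathcal R^\times(O_x)$.

First suppose $x=0$. For any $S$ and any étale neighbourhood $Y$ of the zero section $S\subset\mathbb A^1_S$, Mayer–Vietoris and strict invariance give a natural decomposition
$$\mathcal R(Y-S)=\ker\big(\mathcal R(Y)\to\mathcal R(S)\big)\oplus\mathcal R(\mathbb G_{m,S}).$$
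Let $\mathrm{sp}$ be the second projection. In particular,
$$\mathcal R(K_x)=\mathfrak a\oplus\mathcal R(\mathbb G_{m,K}),\qquad\mathfrak a=\ker\big(\mathcal R(O_x)\to\mathcal R(K)\big).$$

Let $a\in\mathfrak a$ and $b\in\mathcal R(\mathbb G_{m,K})$. Take $S=\mathbb A^1_K$ with coordinate $\lambda$. By homotopy invariance, $\mathrm{sp}(a(\lambda t)b(t))$ is independent of $\lambda$. It vanishes at $\lambda=0$, so $\mathrm{sp}(ab)=0$. Thus $\mathfrak a$ is an ideal and $\mathrm{sp}$ is a ring homomorphism. Put $v=\mathrm{sp}(u)$. Then $(u/v)^{\pm1}\in1+\mathfrak a$, as required.

For general $x$, let $K'$ be its residue field and $x'\in\mathbb A^1_{K'}$ the tautological rational point. Then $O_{x'}=O_x$. The rational case gives $v'\in\mathcal R^\times(\mathbb A^1_{K'}-x')$ with $u/v'\in\mathcal R^\times(O_x)$. Let $v$ be the norm of $v'$ to $\mathbb A^1_K-x$. Over $O_x$, the cover $\mathbb A^1_{K'}\to\mathbb A^1_K$ splits into the section through $x'$ and a part on which $v'$ is a regular unit. Hence $v/v'\in\mathcal R^\times(O_x)$. ∎

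*Proof of Theorem C.* The sheaf $B\mathrm{GL}_1E$ classifies $E$-modules that are Nisnevich-locally free of rank one. We show that it is $\mathbb A^1$-invariant.

Let $f:\mathbb A^1_S\to S$ be the projection. The functor $f^*$ is fully faithful, and its left adjoint $f_\sharp$ commutes with base change. Let $\mathcal L$ be a locally free rank one module over $\mathbb A^1_S$. Each fibre $\mathbb A^1_K$ has Nisnevich homotopy dimension at most one. So $\mathcal L$ is classified on that fibre by a class in $H^1(\mathbb A^1_K,\mathcal R^\times)$, and it is trivial there by Lemma 8.1.

Hence $\mathcal L\to f^*f_\sharp\mathcal L$ is an equivalence on every fibre, and so it is an equivalence by (I4). Thus $\mathcal L$ is the pullback of its restriction to the zero section. This proves $\mathbb A^1$-invariance.

By (I3), $\mathcal R^\times=\pi_1B\mathrm{GL}_1E$ is strictly $\mathbb A^1$-invariant. So $\mathrm{GL}_1E$ is strictly grouplike, and Theorem A shows that $\mathrm{gl}_1E:=L[\mathrm{GL}_1E]$ has the required property.

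Finally, $J:K\to\mathrm{Pic}(\mathrm{SH})$ is a map of presheaves with finite étale transfers, given by pushforward on the source and by norms on the target [BH, §16.2]. On the connected components of the identity it restricts to a map $B\mathrm{GL}_\infty\to B\mathrm{GL}_1(\mathbf 1)$ of connected objects of $\mathbf H^{\text{fét}}$. By Theorem A it is an infinite $\mathbb P^1$-loop map. ∎
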